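\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\smallo}{\mathfrak o}
\newcommand{\fw}{\mathfrak w}
\newcommand{\kk}{\boldsymbol k}
\newcommand{\KK}{\boldsymbol K}
\newcommand{\der}{\partial}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Te}{T^{\mathrm e}}
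\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Tay}{Tay}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Model completeness for hyperseries with derivation and hyperexponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Hy$ be the ordered valued differential field of finitely nested hyperseries. We show that the expansion of $\Hy$ by the exponential, the restricted analytic functions, and the hyperexponentials of all ordinal strengths is model complete, and we axiomatize its theory. This expansion is o-minimal at infinity, and the structure it induces on the constant field is $\R_{\an,\exp}$. The analogous results hold without restricted analytic functions. In that case, the expansion by the hyperexponentials of finite strength is decidable relative to the real exponential field.
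\end{abstract}
\maketitle

\section*{Introduction}
\noindent
Throughout, $\cR$ is either the ordered field of real numbers or its expansion $\R_{\an}$ by all restricted analytic functions. We put $T\coloneqq\Th(\cR)$ and $\Te\coloneqq\Th(\cR,\exp)$. Both theories are model complete and o-minimal~\cite{DMM94,Wi96}. Let $\Hy$ be the field of \textbf{finitely nested hyperseries}. It was constructed in~\cite{BHK21}, following~\cite{Sc01,DHK19}, and equipped with a derivation $\der$ in~\cite{Ba22}. It extends the field $\T$ of transseries and expands naturally to a model of $\Te$. For each ordinal $\mu$, it carries a \textbf{hyperlogarithm} $L_{\omega^\mu}$ of strength $\mu$, an increasing bijection of the class of positive infinite elements. Here
\[
L_1\ =\ \log,\qquad L_{\omega^{\mu+1}}\circ L_{\omega^\mu}\ =\ L_{\omega^{\mu+1}}-1.
\]
For $\alpha=\omega^{\mu_1}+\cdots+\omega^{\mu_k}$ with $\mu_1\geq\cdots\geq\mu_k$, we set $L_\alpha\coloneqq L_{\omega^{\mu_k}}\circ\cdots\circ L_{\omega^{\mu_1}}$, and we call $E_\alpha\coloneqq L_\alpha^{-1}$ a \textbf{hyperexponential}. Already $E_\omega$ grows faster than every iterate of $\exp$.

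\medskip\noindent
Hyperseries are meant to be a universal domain for regular growth rates; see~\cite{ADH18}. As a differential field, $\Hy$ is an elementary extension of $\T$, so it is tame by the work of Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH17}. This says nothing about the functions for whose sake $\Hy$ was built. In this article, we show that tameness survives when all of them are added. Fix an ordinal $\nu\geq1$. Let $\cL_\nu$ be the language of $\Te$, extended by symbols for the valuation ring $\cO$, the derivation $\der$, and the functions $L_{\omega^\mu}$ with $\mu<\nu$. Let $\Hy_\nu$ be $\Hy$ as an $\cL_\nu$-structure.

\begin{theoremA}[Proposition~\ref{prop-model} and Theorem~\ref{thm-main}]\label{thm-A}
The theory of $\Hy_\nu$ is model complete. It is axiomatized by the schemes \textup{(H1)--(H5)} below, together with the assertion that the derivation is small.
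\end{theoremA}

\noindent
Since $\nu$ is arbitrary, this covers all strengths simultaneously. The proof also describes the asymptotic behavior of definable sets and functions. Definability is always with parameters.

\begin{theoremA}[Corollary~\ref{cor-tame}]\label{thm-B}\
\begin{enumerate}[(i)]
\item Every subset of $\R^n$ definable in $\Hy_\nu$ is definable in $(\cR,\exp)$.
\item Every definable subset of $\Hy_\nu$ contains or is disjoint from an interval $(a,+\infty)$.
\item Every definable unary function on $\Hy_\nu$ is eventually bounded by $E_\alpha$ for some $\alpha<\omega^\nu$.
\end{enumerate}
\end{theoremA}

\noindent
Consider, for example, a system of differential equations and inequalities with real parameters, in which the unknowns and their derivatives may occur inside hyperexponentials. By (i), the parameters for which the system is solvable in $\Hy$ form a set definable in $\R_{\an,\exp}$. By (iii), no $L_{\omega^\nu}$ is definable from the derivation and the hyperlogarithms of lower strength. Our axioms are effective, which gives the following:

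\begin{theoremA}[Corollary~\ref{cor-dec}]\label{thm-C}
If $\cR$ is the real field and $\nu\leq\omega$, then $\Th(\Hy_\nu)$ is decidable relative to $\Th(\R_{\exp})$. In particular, it is decidable if Schanuel's conjecture holds.
\end{theoremA}

\noindent
The study of o-minimal expansions of such valued differential fields was begun by Kaplan~\cite{Ka22}, who constructed spherically complete immediate extensions of $T$-convex $T$-differential fields. It was continued in~\cite{Ka23,KP23}. The main results of those papers assume power boundedness, so they exclude even the exponential. The closest earlier model completeness theorem is in~\cite{Ka24}. It concerns $\T$ with the map $(f,r)\mapsto f^r$ for $r\in\R$, a proper reduct of $\T_{\exp}$. In another direction, Chernikov, Kaplan, and Padgett~\cite{CKP26} recently proved that $\R_{\an}$ with one analytic Abel function of $\exp$ is o-minimal. That structure has no derivation, and we do not use their theorem. However, two ingredients of our Sections~\ref{sec-hyperlog}--\ref{sec-bases} already appear in their proof: the approximation of iterated logarithms by means of the derivatives of an Abel function, and its combination with Hermite interpolation. For related uses of the independence of derivatives, see~\cite{Bo86,LG10}.

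\subsection*{Outline}
We prove Theorem~\ref{thm-A} by extending embeddings. The first obstacle is local. In $\Hy$, a hyperlogarithm is given near each point by its Taylor series, but in an abstract model this series has no sum. In Section~\ref{sec-hyperlog}, we show that the Taylor coefficients are birationally equivalent to elements with independent values, and that this property is stable under small perturbations. In Section~\ref{sec-analytic}, we deduce that on any finite set of points, finitely many hyperlogarithms agree with their Taylor series under a suitable embedding into a Hahn field. This gives a theory of analytic functions in every model.

\medskip\noindent
In Section~\ref{sec-bases}, we adjoin elements to subfields closed under these functions. We also adjoin a new \emph{germ} of a hyperlogarithm, by replacing the germ with an interpolation polynomial and solving a fixed point problem for the nodes. Section~\ref{sec-ladders} iterates this to adjoin a transfinite sequence $(L_\alpha z)$. Section~\ref{sec-immediate} treats immediate extensions. As in~\cite{Ka22}, we look for the first derivative of a pseudolimit which can be approximated by a function of the lower derivatives. The resulting equation is either solved by a Hensel lemma or replaced by an algebraic one. The steps are assembled in Section~\ref{sec-main}, whose overall plan is adapted from~\cite[Sections 16.1 and 16.2]{ADH17}.

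\subsection*{Notation and conventions}
We let $\mu,\eta$ range over ordinals below $\nu$, and $\alpha,\beta$ over ordinals below $\omega^\nu$. Our terminology for $H$-fields is that of~\cite{ADH17}. An $H$-field $M$ has constant field $C$, valuation ring $\cO=C+\smallo$, valuation $v\colon M^\times\to\Gamma$, and the associated relations $\preceq,\prec,\asymp,\sim$. Subscripts indicate the corresponding objects for a subfield $F$, and $F^{>C}\coloneqq\{a\in F:a>C\}$. We write $a'\coloneqq\der a$ and $a^\dagger\coloneqq a'/a$, and $\log_n$ is the $n$-th iterate of $\log$. For nonzero $a,b\not\asymp1$, the relations $a\prec b$ and $a\sim b$ are equivalent to $a'\prec b'$ and $a'\sim b'$, respectively. For $x>C$, the derivation $\der/x'$ maps $\cO$ into $\smallo$. We use these facts freely. A \textbf{ball} of $F$ is a set $a+b\smallo$ with $a\in F$ and $b\in F^\times$.

\medskip\noindent
The field $\Hy$ is a proper class. We prove that it satisfies each of our axioms, and all model theory is then done with set-sized models.

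\section{Hyperlogarithms on $H$-fields}\label{sec-hyperlog}
\noindent
An $H$-field is \textbf{$H$-closed} if it is $\omega$-free, newtonian, and Liouville closed. Let $E$ be an $H$-field and let $y$ be an element of an $H$-field extension such that $v(y-E)$ has no largest element. Recall that $Z(E,y)$ consists of the nonzero differential polynomials $P$ over $E$ with the following property: whenever $a,d\in E$ and $y-a\prec d$, there is a nonzero $b\prec d$ in $E$ such that $P(a+bY)$ has positive Newton degree.

\begin{fact}[\cite{ADH17}]\label{fact-adh}
Let $E$ be a real closed $H$-field with nontrivial derivation.
\begin{enumerate}
\item The property of being $\omega$-free passes to increasing unions and to differentially algebraic $H$-field extensions. Moreover, $E$ is $\omega$-free if it is an ungrounded union of grounded $H$-subfields, or if it is an $H$-subfield of an $\omega$-free $H$-field $M$ with $E^{>C}$ coinitial in $M^{>C}$.
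\item If $E$ is $\omega$-free, then for each $s\in E$ there is $w\succ1$ in $E$ with $s-w^{\dagger\dagger}\succeq w^\dagger$.
\item If $E$ is $\omega$-free and $Z(E,y)$ has an element of order at most $r$, then $E$ has an immediate $H$-field extension generated by an element $y_1$ such that $v(y_1-a)=v(y-a)$ for all $a\in E$ and $y_1,\ldots,y_1^{(r)}$ are algebraically dependent over $E$.
\item If $E$ is $\omega$-free, then each immediate differentially algebraic $H$-field extension of $E$ embeds over $E$ into each $H$-closed extension of $E$.
\item If $E$ is $H$-closed, then each monic linear differential operator over $E[\mathrm i]$ is surjective on $E[\mathrm i]$ and is a product of monic operators of order one.
\end{enumerate}
\end{fact}

\noindent
For (1) and (2), see Sections 11.6 and 11.7 and Theorem 13.6.1 of~\cite{ADH17}. Item (3) is Lemma 11.4.8 there, and (5) is in Section 14.5. For (4), a newtonization of $E$ embeds into a newtonization of the given extension, and this embedding is onto by~\cite[Theorem 14.0.2]{ADH17}.

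\medskip\noindent
Here are the first two axiom schemes for an $\cL_\nu$-structure $M$.
\begin{enumerate}
\item[(H1)] $M$ is an $H$-closed field and a model of $\Te$, with $C$ as an elementary $\Te$-submodel. The derivation obeys the chain rule for $\exp$ and, on the open unit cube, for the restricted analytic functions in the language.
\item[(H2)] Each $L_{\omega^\mu}$ is an increasing bijection of $M^{>C}$, and is zero elsewhere. On $M^{>C}$, we have $L_1=\log$, we have $L_{\omega^{\mu+1}}\circ L_{\omega^\mu}=L_{\omega^{\mu+1}}-1$ when $\mu+1<\nu$, and $L_\beta<L_\alpha$ when $\alpha<\beta$.
\end{enumerate}
For $\alpha<\beta$, put $L_{\alpha,\beta}\coloneqq L_\beta\circ E_\alpha$. A \textbf{germ} is a pair $(G,a)$ with $G=L_{\alpha,\beta}$ and $a>C$. We call $a$ its \textbf{center}, and we think of the germ as the function $X\mapsto G(a+X)$ on $\smallo$. The germ is \textbf{slow} if $\beta\geq\alpha+\omega$. In that case $C<G(a)<\log_na$ for all $n$; otherwise $G$ is an iterate of $\log$. We define the derivatives of $G$ by
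\[
G^{[k]}(a)\ \coloneqq\ (\der/a')^k\big(G(a)\big).
\]
They obey the usual formulas for compositions. Using these derivatives at repeated nodes, we can form Hermite interpolation polynomials and divided differences $G[p_0,\ldots,p_k]$.
\begin{enumerate}
\item[(H3)] If $(G,a)$ is slow, $k\geq1$, and $p_0,\ldots,p_k\in a+\smallo$, then $G[p_0,\ldots,p_k]\preceq G^{[1]}(a)\,a^{1-k}$.
\end{enumerate}
From now on, $M$ satisfies (H1)--(H3).

\begin{lemma}\label{lem-logratio}
Let $w,u>C$ with $u\preceq\log w$. Then $w\preceq w'/u'\prec w(\log w)^2$, so $\log(w'/u')\sim\log w$.
\end{lemma}
\begin{proof}
We have $(1/\log w)'\prec u'\preceq(\log w)'$.
\end{proof}

\noindent
Thus $a^{-2}\prec G^{[1]}(a)\prec1$ for a slow germ $(G,a)$. With (H3), this shows that every germ maps $a+\smallo$ into $G(a)+\smallo$.

\subsection{Independence of derivatives}\label{subsec-indep}
Let $b,u>C$ with $u<\log_nb$ for all $n$. Put $\ell_n\coloneqq\log_nb$ and
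\[
D\coloneqq\der/b^\dagger,\qquad \pi\coloneqq b'/u',\qquad f\coloneqq\log\pi,\qquad U_k\coloneqq\pi\, b^{k-1}(\der/b')^ku\quad(k\geq1).
\]
Define $s_1\coloneqq1/f$ and $s_{n+1}\coloneqq Df-1+Ds_n/s_n$.

\begin{lemma}\label{lem-indep}
For $n\geq1$, we have $s_n\sim(\ell_1\cdots\ell_n)^{-1}$, $U_n\preceq1$, and
\[
\Q(f,U_2,\ldots,U_n)\ =\ \Q(f,Df,\ldots,D^{n-1}f)\ =\ \Q(s_1,\ldots,s_n).
\]
\end{lemma}
\begin{proof}
Lemma~\ref{lem-logratio} gives $f-(\ell_1+\cdots+\ell_n)=\log(\ell_n'/u')\sim\ell_{n+1}$ for all $n\geq0$. Thus $s_1\sim1/\ell_1$. If the estimate holds for $s_n$, then $f-\ell_1+\log s_n\sim\ell_{n+2}$, and applying $D$ gives the estimate for $s_{n+1}$. We have $U_1=1$ and $U_{k+1}=DU_k-(k-1+Df)U_k$. This gives the first equality, and also $U_n\preceq1$, since $Df\sim1$ and $D\cO\subseteq\smallo$. The second equality follows from $Df=(1+s_2)/(1-s_1)$ and $Ds_n=s_n(s_{n+1}+1-Df)$.
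\end{proof}

\noindent
The values $vs_n$ are $\Q$-linearly independent. Hence $f,U_2,U_3,\ldots$ are algebraically independent, and each nonzero $w\in\Q(s_1,s_2,\ldots)$ satisfies $b^{-q}\prec w\prec b^q$ for all $q\in\Q^>$. Write $s_n=S_n(f,U_2,\ldots,U_n)$. The rational maps $(S_1,\ldots,S_n)$ are birational over $\Q$ and do not depend on $M$, $b$, or $u$. Expanding numerator and denominator gives
\begin{equation}\label{eq-perturb}
\widetilde U_k-U_k\preceq b^{-1}\ \text{ for }2\leq k\leq n\quad\Longrightarrow\quad S_n(f,\widetilde U_2,\ldots,\widetilde U_n)/s_n-1\ \preceq\ b^{-1/2}.
\end{equation}
Suppose now that $u=G(b)$ for a slow germ $(G,b)$. Its \textbf{normalization} is the function $\phi(X)\coloneqq\pi\big(G(b+X)-u\big)$ on $\smallo$, with Taylor series $\sum_{k\geq1}U_kb^{1-k}X^k/k!$ at $0$. For $k\geq1$ and $p_0,\ldots,p_k\in\smallo$, we have
\begin{equation}\label{eq-divdiff}
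k!\,b^{k-1}\phi[p_0,\ldots,p_k]-U_k\ \preceq\ b^{-1}.
\end{equation}
Indeed, moving the nodes to $0$ one at a time expresses $\phi[p_0,\ldots,p_k]-\phi[0,\ldots,0]$ as an $\smallo$-linear combination of divided differences of order $k+1$, and (H3) applies to these.

\section{Analytic functions}\label{sec-analytic}

\subsection{Hahn embeddings}
Let $\kk\supseteq C$ be a model of $T$, let $\Gamma^+\supseteq\Gamma$ be a divisible ordered abelian group, and put $\KK\coloneqq\kk(\!(t^{\Gamma^+})\!)$. A \textbf{Hahn embedding} is a field embedding $\iota\colon M\to\KK$ which fixes $C$, preserves $v$, and sends $g(c+\epsilon)$ to the Taylor series of $g$ at $c$, evaluated at $\iota\epsilon$. Here $g$ is $\exp$ or a restricted analytic function in the language, $c$ is a tuple of constants in the open unit cube, and $\epsilon$ is infinitesimal.

\begin{lemma}\label{lem-hahn}
We can choose $\kk$ and $\Gamma^+$ so that, for any family $(a_j)$ in $M^>$ with $\Q$-linearly independent values, some Hahn embedding sends each $a_j$ to $t^{va_j}$.
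\end{lemma}
\begin{proof}
Suppose $\cR=\R_{\an}$, and take $\kk=C$ and $\Gamma^+=\Gamma$. Then $\KK$ is a model of $T$ by Taylor expansion~\cite[Example 3.6]{Ka22}. Extend $(a_j)$ so that its values form a basis of $\Gamma$, and adjoin the $a_j$ to $C$ one at a time, taking $T$-definable closures. By the Wilkie inequality~\cite[Corollary 5.6]{vdD97}, the value group at each stage is spanned by the values adjoined so far. So the next $a_j$ and $t^{va_j}$ realize corresponding cuts. We obtain a common $T$-submodel of which $M$ and $\KK$ are immediate extensions. Since $T$ is power bounded, spherically complete immediate extensions exist and are unique~\cite[Corollary 1.12]{Ka22}, so $M$ embeds into $\KK$.

If $\cR$ is the real field, view $(M,C)$ as a tame pair of models of the theory of the real field with restricted exponentiation. The theory of proper tame pairs is complete~\cite{DL95}. Hence some elementary extension of $(M,C)$ expands to a tame pair of models of $\Th(\R_{\an})$, and we apply the first case to that pair.
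\end{proof}

\noindent
We fix such $\kk$ and $\Gamma^+$. For a $\kk$-algebra $A$ and a tuple $X$ of variables, consider the ring $A[[X]](\!(t^{\Gamma^+})\!)$; compare~\cite{CL11}. An element is \textbf{integral} if its support is nonnegative. It is \textbf{small} if, in addition, its coefficient at $t^0$ has constant term zero. By Neumann's lemma, these rings are closed under partial derivatives, difference quotients, and substitution of small series. If $h(X,W)$ is a tuple of the same length as $W$, and the entries of $h$ and $\partial h/\partial W$ are small, then $W=h(X,W)$ has a unique small solution: solve formally at $t^0$ and lift by Hensel's lemma. We put $\KK\{X\}\coloneqq\kk[[X]](\!(t^{\Gamma^+})\!)$. Its elements are the power series over $\KK$ whose coefficients have jointly well-ordered support, and they can be re-expanded at any infinitesimal point.

\medskip\noindent
Every function $g$ on $\smallo^n$ that we consider comes with a formal Taylor series $\Tay_pg\in M[[X]]$ at each $p\in\smallo^n$. We say that $\iota$ is \textbf{adapted to $g$ at $p$} if $\iota(\Tay_0g)\in\KK\{X\}$ and the expansion of this series at $\iota p$ is $\iota(\Tay_pg)$.

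\begin{proposition}\label{prop-adapted}
Given finitely many germs and a finite set $S\subseteq\smallo$, some Hahn embedding is adapted to each of these germs at each point of $S$.
\end{proposition}

\noindent
We first remove the dependencies caused by the functional equations. Let $\equiv_\mu$ be the equivalence relation on $M^{>C}$ generated by $a\equiv_\mu a+\epsilon$ for $\epsilon\prec1$ and $a\equiv_\mu L_{\omega^\eta}(a)$ for $\eta<\mu$. Then
\begin{equation}\label{eq-merge}
a\equiv_\mu b\quad\Longrightarrow\quad L_{\omega^\mu2}(a)-L_{\omega^\mu2}(b)\ \prec\ 1.
\end{equation}
To see this for $b=L_{\omega^\eta}(a)$, put $\lambda\coloneqq\omega^{\eta+1}$. Then $L_\lambda b=L_\lambda a-1$, so $L_{\lambda+1}b-L_{\lambda+1}a\prec1$, and we apply $L_{\lambda+1,\omega^\mu2}$.

\begin{lemma}\label{lem-separate}
Given finitely many germs, there are finitely many slow germs $(G_j,b_j)$, with $b_i\not\equiv_1b_j$ for $i\neq j$, such that each given germ is obtained from these and from germs of $\log$ by composition, infinitesimal translation of centers, and addition of integers.
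\end{lemma}
\begin{proof}
Say that a germ of $L_{\alpha,\omega^\mu}$ has strength $\mu$. By comparing Cantor normal forms, we see that each $L_{\alpha,\beta}$ is a composition of such functions. So assume that each given germ has a strength, and that all strengths are at most $\eta$. We prove by induction on $\eta$ that the lemma holds with each $b_j$ being $\equiv_\eta$-equivalent to a given center. For $\eta=0$, all the germs are germs of $\log$.

Let $\eta>0$, and write the germs of strength $\eta$ as $(L_{\alpha_i,\omega^\eta},L_{\alpha_i}w_i)$. If $\eta$ is a successor, let $\mu$ be its predecessor. Otherwise, take $\mu<\eta$ so large that it bounds all the other strengths, that $\alpha_i<\omega^\mu$, and that $w_i\equiv_\eta w_j$ implies $w_i\equiv_\mu w_j$. Put $\Lambda\coloneqq L_{\omega^\mu}$, and consider the $w_i$ in one $\equiv_\eta$-class. By~\eqref{eq-merge}, there are arbitrarily large $k_i$, all equal if $\eta$ is a limit, such that the $\Lambda^{k_i}w_i$ lie in a single set $b+\smallo$. We factor
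\[
L_{\alpha_i,\omega^\eta}\ =\ L_{\omega^\mu k_i,\omega^\eta}\circ L_{\alpha_i,\omega^\mu k_i}.
\]
The left factors differ by integers, so they come from one slow germ with center $b$. The right factors are compositions of germs of strength $\mu$, with centers $\equiv_\mu$-equivalent to elements $\Lambda^kw_i$ with $k<k_i$. By~\eqref{eq-merge}, the elements $\Lambda^kw_i$ for $k\in\N$ are pairwise $\equiv_\mu$-inequivalent. So $b$ is not $\equiv_\mu$-equivalent to any of these centers. If the $k_i$ are large, then neither is it $\equiv_\mu$-equivalent to the center of a given germ of lower strength. Do this for each class, and apply the induction hypothesis for $\mu$ to all the old and new germs of strength at most $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-adapted}]
Every Hahn embedding is adapted to the germs of $\log$. After enlarging $S$, we may therefore assume that $0\in S$ and that our germs are the $(G_j,b_j)$ of Lemma~\ref{lem-separate}. The values $v(\log_kb_j)$ lie in distinct archimedean classes. Indeed, if $v(\log_kb_i)$ and $v(\log_lb_j)$ lie in the same class, then $\log_{k+3}b_i-\log_{l+3}b_j\prec1$.

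Let $p_0,p_1,\ldots$ list each element of $S$ infinitely often, with $p_0=p_1=0$. For each of our germs $(G,b)$, with normalization $\phi$, put
\[
d_k\coloneqq\phi[p_0,\ldots,p_k],\qquad\widetilde U_k\coloneqq k!\,b^{k-1}d_k,\qquad\tilde s_n\coloneqq S_n(f,\widetilde U_2,\ldots,\widetilde U_n).
\]
Then $\tilde s_n\sim s_n$ by~\eqref{eq-perturb} and~\eqref{eq-divdiff}. Lemma~\ref{lem-hahn} gives one $\iota$ which sends $b$ and all the $\tilde s_n$ to monomials, for all of our germs at once. As $\widetilde U_k\in\Q(\tilde s_1,\ldots,\tilde s_k)$, the support of $\iota d_k$ lies within $|vb|/3$ of $(k-1)|vb|$. These supports are thus disjoint, with well-ordered union. By Neumann's lemma, the Newton series
\[
\sum_{k\geq1}\iota(d_k)\prod_{j<k}(X-\iota p_j)
\]
has a sum in $\KK\{X\}$. Its partial sums are the images of Hermite interpolation polynomials of $\phi$, and its tails vanish to arbitrarily high order on $\iota S$. So its expansion at $\iota p$ is $\iota(\Tay_p\phi)$ for each $p\in S$.
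\end{proof}

\noindent
By Proposition~\ref{prop-adapted}, the conditions ``$\iota$ is adapted to a given germ at a given point'' generate a proper filter on the set of Hahn embeddings. The phrase \textbf{almost all $\iota$} refers to this filter. A function $g$ on $\smallo^n$ is \textbf{represented} if, for each $p$, almost all $\iota$ are adapted to $g$ at $p$.

\subsection{The remaining axioms}
The \textbf{basic functions} are the germs, the function $\exp X$ on $\smallo$, and, when $\cR=\R_{\an}$, the functions $g(c+X)$ on $\smallo^n$ with $g$ restricted analytic and $c$ a tuple of constants in the open unit cube. A function on $\smallo^n$ is \textbf{small} if its values lie in $\smallo$. The \textbf{analytic functions} on the sets $\smallo^n$, for $n\geq0$, are generated from polynomials and basic functions by the following operations:
\begin{enumerate}[(i)]
\item sums, products, partial derivatives, and difference quotients $\big(g(X,W)-g(X,0)\big)/W$;
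\item compositions $g(h_1,\ldots,h_m)$, where the $h_j$ are small;
\item passage from $h(X,W)=(h_1,\ldots,h_m)$ to the components of the solution $W(X)\in\smallo^m$ of $W=h(X,W)$, where the $h_j$ and $\partial h_j/\partial W_k$ are small.
\end{enumerate}
Taylor series are computed formally at each step; in particular, this defines a difference quotient at $W=0$. A \textbf{term} is a description of such a construction. It is \textbf{legal} if the smallness conditions hold at each step. Operation (iii) is justified, by recursion on terms, by the first of the following schemes.
\begin{enumerate}
\item[(H4)] For $h$ as in (iii) and $p\in\smallo^n$, the equation $W=h(p,W)$ has a unique solution in $\smallo^m$.
\item[(H5)] Let $x>C$, $\delta\coloneqq\der/x'$, $\fw\succeq x$, and $r\geq1$. Let $H$ be analytic on $\smallo^r$, with all values $\preceq\fw$ and with $H(0)\prec\fw^{-7r}$. Then there is $z\preceq\fw^{3r}H(0)$ with $\delta^rz=H(z,\delta z,\ldots,\delta^{r-1}z)$.
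\end{enumerate}
For terms of a fixed shape, legality and each Taylor coefficient are uniformly definable in the parameters. So these are first-order schemes. Let $T_\nu$ be the theory axiomatized by (H1)--(H5). Its axioms are unaffected when $\der$ is multiplied by a positive element.

\begin{lemma}\label{lem-gauss}
Let $M\models T_\nu$ and let $g$ be analytic on $\smallo^n$. Then $g$ is represented, so $g=0$ if $\Tay_0g=0$. Otherwise, $\Tay_0g$ has a coefficient of least valuation; we let $\|g\|$ denote such a coefficient. Then:
\begin{enumerate}
\item for $p\in\smallo^n$, each coefficient of $\Tay_pg-\Tay_0g$ is $\prec\|g\|$;
\item if $\Tay_0g$ has order at least $N$, then $g(p)\preceq\|g\|\max_j|p_j|^N$;
\item $\|g\|\preceq1$ if and only if all values of $g$ are $\preceq1$;
\item $g$ is small if and only if $\|g\|\preceq1$ and $g(0)\prec1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $g$ is represented. The existence of $\|g\|$, as well as (1) and (2), can be read off in $\KK\{X\}$. If $\|g\|\succ1$, take a nonzero $\rho\prec1$ such that $g(\rho X)$ still has a coefficient $\succ1$. Only finitely many of its coefficients have least valuation, so $g(\rho q)\succ1$ for some $q\in\Q^n$. This gives (3), and (4) follows.

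Polynomials and basic functions are represented. By (4), small represented functions are represented by small series. The Taylor series at a point of the result of (i), (ii), or (iii) depends on the Taylor series of the inputs at only finitely many points. Since the same operations are available in $\KK\{X\}$, with uniqueness in (iii), all analytic functions are represented.
\end{proof}

\subsection{Hyperseries}
We use only the following properties of $\Hy$. The last assertion of (3) is due to Bagayoko; see also~\cite[Section 6]{PC24}.

\begin{fact}[\cite{DHK19,BHK21,Ba22}]\label{fact-H}\
\begin{enumerate}
\item $\Hy=\R[[\mathfrak M]]$ consists of all series with well-based set support in a class $\mathfrak M$ of monomials. It is a model of $\Te$, in which $\exp$ and the restricted analytic functions are given by Taylor expansion near real points, and it satisfies \textup{(H2)}.
\item For each germ $(G,a)$ and each $\epsilon\prec a$, the family $\big(G^{[k]}(a)\epsilon^k/k!\big)_k$ is summable, with sum $G(a+\epsilon)$.
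\item The derivation is small and strongly linear, with constant field $\R$, and $\Hy$ is $H$-closed.
\end{enumerate}
\end{fact}

\noindent
In (1), the axioms of $\Te$ are checked using~\cite{DMM94}. Item (2) combines the Taylor axiom for hyperserial fields with the chain rule, since $L_{\alpha,\beta}$ is composition with a logarithmic hyperseries.

\begin{proposition}\label{prop-model}
$\Hy_\nu\models T_\nu$.
\end{proposition}
\begin{proof}
Fact~\ref{fact-H} gives (H1) and (H2). For a slow germ, Lemma~\ref{lem-indep} gives $G^{[k]}(a)\preceq G^{[1]}(a)a^{1-k}$, so (H3) follows by Taylor expansion. By Fact~\ref{fact-H}(2) with $\epsilon=1$, each germ is given by a series in $\R[[X]][[\mathfrak M]]$. By induction on terms, the same holds for each analytic function, and (H4) holds.

Let $x,\delta,\fw,H$ be as in (H5). Write $H=H(0)+\sum_{j<r}a_jX_j+Q$, where $Q$ has order at least two. Over $\Hy[\mathrm i]$, factor
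\[
A\ \coloneqq\ \delta^r-\sum_{j<r}a_j\delta^j\ =\ (\delta-g_r)\cdots(\delta-g_1).
\]
Note that $\delta(\fw^m\cO)\subseteq\fw^{m+1}\cO$ and that $a_j\preceq\fw^{r-j}$. The remainder $R_j$ of $\delta^j$ on right division by $\delta-g_1$ satisfies $R_0=1$ and $R_{j+1}=g_1R_j+\delta R_j$. If $g_1\succ\fw$, then $R_j\sim g_1^j$, contradicting $R_r=\sum_ja_jR_j$. So $g_1\preceq\fw$. The quotient of $A$ by $\delta-g_1$ satisfies the same coefficient bounds with $r-1$ in place of $r$. By induction, $g_j\preceq\fw$ for all $j$.

Let $B=\delta-g_j$. Let $V$ consist of the series in $\Hy[\mathrm i]$ whose support omits the dominant monomial of the nonzero elements of $\ker B$, if there are any. Then $B\colon V\to\Hy[\mathrm i]$ is bijective; let $I_j$ be its inverse. Let $0\neq h\in V$. If $Bh/h=\delta\epsilon$ with $\epsilon\prec1$, then $h\mathrm e^{-\epsilon}\in\ker B$, which is impossible. As $\delta$ is surjective, it follows that $Bh/h\succ\delta\epsilon$ for all $\epsilon\prec1$. Hence $h\prec x^2Bh$, and $B(\epsilon h)\prec Bh$ for all $\epsilon\prec1$.

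Take a set-sized subgroup $\mathfrak N\subseteq\mathfrak M$ such that, with $F\coloneqq\R[[\mathfrak N]]$, the field $F[\mathrm i]$ contains the coefficients of $H$, the $g_j$, and all $\delta\mathfrak n$ and $I_j\mathfrak n$ for $\mathfrak n\in\mathfrak N$. Then $\delta F\subseteq F$. We claim that $I_jb\in F[\mathrm i]$ for $b\in F[\mathrm i]$. If not, remove from $I_jb$ its longest truncation with support in $\mathfrak N$. This leaves $h\in V$ whose dominant monomial is not in $\mathfrak N$, although $Bh\in F[\mathrm i]$. But then $Bh\asymp\mathfrak n$ for some $\mathfrak n\in\mathfrak N$, so $h\asymp I_j\mathfrak n$ because $B$ preserves $\prec$ on $V$. This is a contradiction.

Thus $I\coloneqq\operatorname{Re}\circ I_1\circ\cdots\circ I_r$ is an additive right inverse of $A$ on $F$. The elements $h_k\coloneqq I_{k+1}\cdots I_rb$ satisfy $h_k\preceq\fw^{2r}b$ and $\delta h_k=g_{k+1}h_k+h_{k+1}$. Hence $\delta^jIb\preceq\fw^{3r}b$ for $j<r$. On $\{b\in F:b\preceq H(0)\}$, the map
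\[
\Phi(b)\ \coloneqq\ H(0)+Q(Ib,\ldots,\delta^{r-1}Ib)
\]
satisfies $\Phi(b)-\Phi(c)\preceq\fw^{6r+1}H(0)(b-c)$, so it is a strictly contracting self-map. Since $F$ is spherically complete, $\Phi$ has a fixed point $b$ by~\cite{Pr90}. Take $z\coloneqq Ib$.
\end{proof}

\section{Bases and their extensions}\label{sec-bases}
\noindent
From now on, $M$ and $M^*$ are models of $T_\nu$, where $M$ is $\aleph_0$-saturated and $M^*$ is $|M|^+$-saturated. Stars indicate objects computed in $M^*$.

\medskip\noindent
Let $F$ be a subfield of $M$, put $C_F\coloneqq C\cap F$, and let $J$ be a set of germs with centers in $F$. A term is \textbf{over $(F,J)$} if its parameters lie in $F$ and its germs lie in $J$. We call $(F,J)$ a \textbf{base} if $F$ is a $T$-submodel of $M$, if $\cO_F=C_F+\smallo_F$, and if $F$ contains the value of each nullary legal term over $(F,J)$. A base need not be closed under $\der$. We often suppress $J$, and we write $F\langle y\rangle$ for the base generated by $F$ and $y$ with the same $J$, when it exists.

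\medskip\noindent
An \textbf{embedding} of a base into $M^*$ is an embedding of valued $T$-models which sends constants to constants and preserves the Taylor series, at points of $F$, of the basic functions over $(F,J)$. By Lemma~\ref{lem-gauss}(4) and induction on terms, it preserves legality and Taylor series for all terms over $(F,J)$. It is determined by its values on generators. A \textbf{common base} is a base with an embedding into $M^*$, along which we identify it with its image. \emph{Extensions of common bases are understood to extend the embedding.} In this section, $(F,J)$ is a common base.

\medskip\noindent
Families $(m_j)$ in $M^>$ and $(m_j^*)$ in $(M^*)^>$ are said to \textbf{match over $F$} if the $vm_j$ are $\Q$-linearly independent over $\Gamma_F$ and $vm_j\mapsto vm_j^*$ defines an embedding of ordered $\Q$-vector spaces over $\Gamma_F$.

\subsection{Simple extensions}

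\begin{proposition}\label{prop-simple}
Let $y\in M\setminus F$ and $y^*\in M^*$, and suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $v(y-F)$ has no largest element, and each ball of $F$ containing $y$ contains $y^*$;
\item $y$ and $y^*$ match over $F$;
\item $y$ and $y^*$ are constants realizing the same cut in $C_F$.
\end{enumerate}
Then $F\langle y\rangle$ exists and is a common base via $y\mapsto y^*$. In case \textup{(a)}, it is an immediate extension of $F$. In case \textup{(b)}, its value group is $\Gamma_F\oplus\Q vy$ and its constant field is $C_F$. In case \textup{(c)}, its value group is $\Gamma_F$ and its constant field is the $T$-definable closure of $C_F\cup\{y\}$.

In case \textup{(a)}, let $g(X)$ be a nonzero analytic function over $F\langle y\rangle$. For each sufficiently small ball $a+b\smallo$ of $F$ containing $y$, we have $g(X)=\tilde g\big((y-a)/b,X\big)$ with $\tilde g$ analytic over $F$ and $\|\tilde g\|\asymp\|g\|$.
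\end{proposition}
\begin{proof}
Let $R$ be $F[Y]$ in case (a) and $F[Y^q:q\in\Q]$ in case (b). In case (c), let $R$ be the $F$-algebra generated by the unary functions, defined near $y$, which are $T$-definable over $C_F$. We study terms $g(Y;X)$ with germs in $J$ and parameters in $R$ such that $g(y;X)$ is legal. In case (c), the constants $c$ in the basic functions are also allowed to be such definable functions of $Y$. In case (b), when dealing with finitely many terms, we replace $y$ by a rational power to arrange that all exponents are integers, and that either $vy$ lies between two elements of $\Gamma_F$ or $vy>\Gamma_F$. We call these cases (b1) and (b2).

A \emph{domain} is a set $U\ni y$ of the following kind, with $a,b\in F$. It can be read in $M$ or in $M^*$, and it comes with a $\kk$-algebra $A$.
\begin{enumerate}
\item[(a)] $U=a+b\smallo$, with $A=\kk[[Z]]$ and $Z=(Y-a)/b$.
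\item[(b1)] $U=\{p>0:b\prec p\prec a\}$, with $a,b>0$, $A=\kk[[Z_1,Z_2]]$, and $Z=(Y/a,b/Y)$.
\item[(b2)] $U=\{p>0:p\prec a\}$, with $A=\kk[[Z]]$ and $Z=Y/a$.
\item[(c)] $U$ is an open interval of $C$ with endpoints in $C_F\cup\{\pm\infty\}$, and $A$ is the ring of $C^\infty$-functions on the corresponding interval of $\kk$ which are $T$-definable over $\kk$.
\end{enumerate}
In the definition of a small series, we count $Z$ among the variables. Taylor series in $(Y,X)$ are computed formally from the term; at points of $F$, they have coefficients in $F$ and are the same in both models. We show by induction on $g$ that the following hold in both models, with the same data, for a suitable domain $U$.
\begin{enumerate}[(I)]
\item The term $g(p;X)$ is legal for all $p\in U$. For almost all $\iota$ there is a series in $A[[X]](\!(t^{\Gamma^+})\!)$, multiplied by a power of $Y$ in case (b2), such that these series represent $g$ at each point of $U\times\smallo^n$. In cases (a) and (b2), $g$ is, up to that power of $Y$, an analytic function of $(Z,X)$ over $F$.
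\item Either $g=0$, or there are a unit $e$ of $R$ and a multi-index $\kappa$ such that $g/e$ is represented by integral series in which the coefficient of $X^\kappa$ is $1$ plus a small series. Here $e\in F$ in case (a) and $e\in FY^j$ for some $j\in\Z$ in case (b). In case (c), $e$ is an element of $F$ times a $C_F$-definable function without zeros on $U$.
\end{enumerate}
Property (I) is clear for polynomials and basic functions, and it is preserved by the operations in (i). Suppose $h(y;X)$ is small, and apply (II) to $h(Y;X)$ and $h(Y;0)$. The resulting factors $e$ satisfy $e(y)\preceq1$ and $e(y)\prec1$, respectively. On a smaller domain they are therefore integral and small, respectively, so $h$ is represented by small series. Hence (I) is also preserved by (ii) and (iii). It remains to derive (II) from (I). Assume $g\neq0$.

\emph{Case} (a). For a domain $B\subseteq U$, expand $g$ in the coordinate $Z$ of $B$. Let $d(B)$ be least such that some monomial $Z^{d(B)}X^\kappa$ has a coefficient of least valuation. By Lemma~\ref{lem-gauss}(1), $d(B)$ does not increase as $B$ shrinks, and when it stays the same, the same $\kappa$ works. If $d(B)=0$ for some $B$, we are done. Otherwise, we may assume that $d(B)=d\geq1$ for all $B$. On each $B$, the function $\partial_Y^{d-1}\partial_X^\kappa g(Y;0)$ is then a multiple of $Z-h(Z)$ with $h$ and $\partial h/\partial Z$ small. So it has exactly one zero in $B$, and this zero lies in $F$. Its zero in $U$ therefore lies in every $B$, contrary to the assumption on $v(y-F)$.

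\emph{Case} (b1). Write a representing series as $\sum_{j\in\Z}a_j(X)Y^j$. For $va\leq\gamma\leq vb$, put $\lambda_j(\gamma)\coloneqq v\|a_j\|+j\gamma$ and $\lambda\coloneqq\min_j\lambda_j$. This minimum is attained. Suppose it is attained by $j_1$ at $va$ and by $j_2$ at $vb$. Then $\lambda$ is the minimum of the finitely many $\lambda_j$ with $j_2\leq j\leq j_1$. Put $p\coloneqq\sqrt{ab}\in F$ and $\sigma\coloneqq vp-va>0$. If $j$ attains the minimum somewhere, then for all $k$,
\[
\lambda_j(vp)\ \leq\ \lambda_{j_1}(vp)+|j-j_1|\sigma,\qquad\lambda_k(vp)\ \geq\ \lambda_{j_1}(vp)+(k-j_1)\sigma.
\]
Together with the analogous inequalities for $j_2$, this shows that only finitely many $k$ satisfy $\lambda_k(vp)\leq\lambda_j(vp)$. Call an index $j$ with this finiteness property \emph{accessible}.

The dominant part of the series $g\big(p(1+V);X\big)$ is a finite sum of the dominant parts of the $a_j(X)p^j(1+V)^j$ with $\lambda_j(vp)$ least. The powers $(1+V)^j$ are linearly independent. So the Taylor series of $g$ at $(p,0)$, which is over $F$, determines these $j$ and the dominant parts of these $a_j$, and shows that the latter are defined over $F$. We can remove any finite set of indices $k$ by applying $\prod_k(Y\partial_Y-k)$, and then repeat this argument. Thus the accessible indices $j$ and the dominant parts of the corresponding $a_j$ are defined over $F$, and they do not depend on $\iota$ or on the model. Hence the break points of $\lambda$ lie in $\Gamma_F$, and we can shrink $U$ so that $\lambda=\lambda_j$ for one $j$. Take $e=cY^j$, where $c\in F$ is asymptotic to a coefficient of $a_j$ of least valuation.

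\emph{Case} (b2). Using difference quotients, write $g=Y^j\tilde g(Z,X)$ with $\tilde g$ analytic over $F$ and $\tilde g(0,X)\neq0$. Shrink $a$ so that $\|\tilde g\|\asymp\|\tilde g(0,X)\|$, and take $e=\|\tilde g(0,X)\|Y^j$.

\emph{Case} (c). Since $T$ is polynomially bounded, each definable family of functions on an interval has an $N$ such that its $C^N$-members are determined by their $N$-jet at any one point~\cite{Mi95}. Fix $p\in U\cap C_F$. Taylor expansion at $p$ is injective on $A$. So after dividing $g$ by an element of $F$, we may assume that the representing series have least exponent $0$. Take a nonzero coefficient in $A$ of some $t^0X^\kappa$. Its Taylor series at $p$ has coefficients in $C_F$ and does not depend on $\iota$ or on the model. So this coefficient is a fixed $C_F$-definable function. Shrinking $U$ to avoid its zeros gives (II).

Now let $F'$ be the set of values $g(y)$ of our terms with no variables $X$. It is a ring, and it is closed under terms. By (II), each of its nonzero elements has the form $e(y)(1+\epsilon)$ with $\epsilon\in F'\cap\smallo$. By (iii), $F'$ is thus a henselian valued field, and it has the stated value group and constants. So it is real closed. It is closed under the restricted analytic functions in the language, so it is a $T$-submodel~\cite{DMM94}, and $F'=F\langle y\rangle$. By (I) and (II), the map $g(y)\mapsto g(y^*)$ is a well-defined embedding. The last assertion also follows from (I) and (II).
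\end{proof}

\subsection{Nonsingular zeros}
Let $F_0$ be a subfield of $M$ containing the centers of $J$. A \textbf{system over $(F_0,J)$} is a finite tuple of polynomials over $F_0$ in some variables and in derivatives of basic functions over $(F_0,J)$ applied to these variables. A \textbf{nonsingular zero} is a zero in $M$ of a square system at which the Jacobian is invertible; arguments of basic functions are required to be infinitesimal.

\begin{lemma}\label{lem-nonsing}\
\begin{enumerate}
\item The coordinates of nonsingular zeros of systems over $(F_0,J)$ form a real closed field. It contains the value of each nullary legal term with coefficients in this field and basic functions over $(F_0,J)$.
\item Each nonsingular zero of a system over the base $(F,J)$ has its coordinates in $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), call a series \emph{implicit at $p$} if it is a component of the formal solution $W(X)$ of $\Phi(p+X,W)=0$, where $\Phi$ is a system and $\partial\Phi/\partial W$ is invertible at $(p,W(0))$. By concatenating systems, we see that implicit series are closed under ring operations, inversion of units, differentiation, composition, and formal implicit functions. Induction on terms shows that for each $N$, each $\Tay_pg$ agrees to order $N$ with an implicit series. For a difference quotient at a point with $W=0$, use $\sum_{k=1}^{N+1}\partial_W^kg(X,0)W^{k-1}/k!$. The case of no variables gives (1).

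For (2), we can reach $M$ from $F$ by a continuous chain of simple extensions: first adjoin all constants, after which each new element, up to translation and sign, falls under (a) or (b). Suppose that a nonsingular zero of $\Phi$ first appears at a step $F_1\subseteq F_1\langle y\rangle$, and write it as $g(y)$. By (II), $\Phi(g(Y))$ vanishes on a domain. So $\partial_Yg(y)=0$ by nonsingularity. The derivation of (II) from (I) applies to $\partial_Yg$, which therefore vanishes on a domain. Thus $g$ is constant there. Evaluating at a point of $F_1$ (at $0$ in case (b2)) shows that $g(y)$ lies in $F_1$, a contradiction.
\end{proof}

\noindent
A common base is \textbf{differential} if it is closed under $\der$ and its embedding commutes with $\der$. It is then an $H$-subfield of both $M$ and $M^*$.

\begin{corollary}\label{cor-diff}
Suppose that $F$ is generated by a set $S$ containing $C_F$ and the centers of $J$, and that for each $s\in S$, the element $s'$ lies in $F$ and is the same in both models. Then $F$ is differential.
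\end{corollary}
\begin{proof}
By Lemma~\ref{lem-nonsing}, each element of $F$ is a coordinate of a nonsingular zero $z$ of a system over $(\Q(S),J)$. Apply $\der$ to the system and solve for $z'$.
\end{proof}

\subsection{Adjoining a germ}

\begin{proposition}\label{prop-germ}
Let $u\in F^{>C}$, $b\in M^{>C}$, and $b^*\in(M^*)^{>C^*}$, with $u<\log_nb$ and $u<\log_nb^*$ for all $n$. In the notation of Subsection~\ref{subsec-indep}, suppose that $(\pi,b,\ell_1,\ell_2,\ldots)$ and its starred version match over $F$. Then $F_1\coloneqq F\langle\pi,b,s_1,s_2,\ldots\rangle$ is a common base, with each generator sent to its starred version.

If moreover $u=G(b)=G(b^*)$ with $(G,b)$ slow, then $F_1$ and $J\cup\{(G,b)\}$ generate a common base $F_2$ which is an immediate extension of $F_1$. If $F$ is differential, then so are $F_1$ and $F_2$.
\end{proposition}
\begin{proof}
The first assertion follows from Lemma~\ref{lem-indep} and Proposition~\ref{prop-simple}(b). The last will follow from Corollary~\ref{cor-diff}, since $b'=\pi u'$, $\pi'=\pi f'$, and $\der=b^\dagger D$.

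Put $F_0\coloneqq F\langle\pi,b,s_1\rangle$. Let $F_2$ be the field of coordinates of nonsingular zeros of systems over $\big(F_0,J\cup\{(G,b)\}\big)$, so $F_1\subseteq F_2$. For $p=(p_2,\ldots,p_N)\in\smallo^{N-1}$, let
\[
P_p\ =\ X+\sum_{k=2}^N\widetilde U_k(p)\,b^{1-k}X^k/k!
\]
be the Hermite interpolation polynomial of the normalization $\phi$ at the nodes $0,0,p_2,\ldots,p_N$. By Newton's formula and~\eqref{eq-divdiff}, $\widetilde U_k$ is an analytic function of $p$ with $\widetilde U_k(p)-U_k\preceq b^{-1}$. By~\eqref{eq-perturb},
\[
S_k\big(f,\widetilde U_2(p),\ldots,\widetilde U_k(p)\big)\ =\ s_k\big(1+\zeta_k(p)\big)\qquad(2\leq k\leq N),
\]
where $\zeta_k$ is analytic with values $\preceq b^{-1/2}$. Define $P^*_p$ and $\zeta^*$ in the same way in $M^*$.

Let $z$ be one of the nonsingular zeros defining $F_2$. Choose $p$ to list the infinitesimal coordinates of $z$, each with large multiplicity. Put $\tilde s_k\coloneqq s_k(1+\zeta_k(p))$, and let $F_p\coloneqq F_0\langle\tilde s_2,\ldots,\tilde s_N\rangle$, formed with the germs in $J$ only. This base contains the coefficients of $P_p$, its value group lies in $\Gamma_{F_1}$, and its constant field is $C_F$. The tuple $z$ remains a nonsingular zero when $\phi$ is replaced by $P_p$ in the system. So $z$, and with it $p$, lies in $F_p$ by Lemma~\ref{lem-nonsing}(2). Hence $F_2$ is an immediate extension of $F_1$, and it is a base by Lemma~\ref{lem-nonsing}(1).

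For each $Z\in(\smallo^*)^{N-1}$, Proposition~\ref{prop-simple}(b) gives an embedding $j_Z\colon F_p\to M^*$ over $F_0$ with $\tilde s_k\mapsto s_k^*(1+Z_k)$. Write the entries of $p$ as nullary terms with germs in $J$ and parameters in $F_0[\tilde s_k^{\,q}:2\leq k\leq N,\ q\in\Q]$. Substitute $(s_k^*)^q(1+Z_k)^q$ for $\tilde s_k^{\,q}$. The resulting terms are legal for each value of $Z$. As legality is a pointwise condition, they are legal as terms in the variables $Z$. Thus $h(Z)\coloneqq j_Z(p)$ is a tuple of small analytic functions in $M^*$. By Lemma~\ref{lem-gauss}, $h\circ\zeta^*$ and its partial derivatives are small. So (H4) gives $p^*$ with
\[
p^*\ =\ h\big(\zeta^*(p^*)\big).
\]
For $Z=\zeta^*(p^*)$, the embedding $j_Z$ sends $p$ to $p^*$ and, by birationality, $P_p$ to $P^*_{p^*}$. It therefore preserves as many derivatives of $\phi$ as we please at the infinitesimal coordinates of $z$.

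Any finite subset of $F_2$ occurs among the coordinates of some $z$. So the conditions defining an embedding of $F_2$ over $F_0$ are finitely satisfiable in $M^*$, and saturation provides such an embedding. It preserves $\Tay_0\phi$, so it sends each $s_k$ to $s_k^*$.
\end{proof}

\section{Ladders and good bases}\label{sec-ladders}
\noindent
Let $1\leq\theta\leq\omega^\nu$. A \textbf{ladder of length $\theta$} from $z$ to $u$ is given by elements $z,u>C$ such that $u=L_\theta z$ if $\theta<\omega^\nu$, and $u<L_\alpha z$ for all $\alpha$ if $\theta=\omega^\nu$. For $\alpha<\theta$, put
\[
z_\alpha\coloneqq L_\alpha z,\qquad\pi_\alpha\coloneqq z_\alpha'/u',
\]
and put $z_\theta\coloneqq u$ and $\pi_\theta\coloneqq1$. Then $z_\alpha=\pi_\alpha/\pi_{\alpha+1}$, and Lemma~\ref{lem-logratio} gives
\begin{equation}\label{eq-logpi}
\log\pi_\alpha\ \sim\ z_{\alpha+1}\qquad(\alpha<\theta),
\end{equation}
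with equality if $\alpha+1=\theta$. The \textbf{germs of the ladder} are the $(L_{\alpha,\beta},z_\alpha)$ with $\alpha<\beta\leq\theta$ and $\beta<\omega^\nu$.

\begin{proposition}\label{prop-ladder}
Let $F$ be a differential common base, let $u\in F$, and consider ladders of length $\theta$ from $z\in M$ and from $z^*\in M^*$ to $u$. Suppose that $(\pi_\alpha)_{\alpha<\theta}$ and $(\pi^*_\alpha)_{\alpha<\theta}$ match over $F$. Then $F$, the germs of the ladder, and the elements $z_\alpha$ and $\log\pi_\alpha$ with all their derivatives generate a differential common base. Each generator is sent to its starred version. This base has constant field $C_F$ and value group $\Gamma_F\oplus\bigoplus_{\alpha<\theta}\Q v\pi_\alpha$.
\end{proposition}
\begin{proof}
Consider the finite sets $B\subseteq[0,\theta]$ containing $0$ and $\theta$ in which any consecutive elements $\alpha<\gamma$ satisfy $\gamma=\alpha+1$ or $\gamma\geq\alpha+\omega$. Every finite subset of $[0,\theta]$ lies in such a set. Given $B$, we adjoin the $z_\alpha$ for $\alpha\in B$ in decreasing order of $\alpha$. Let $\alpha<\gamma$ be consecutive, with $z_\gamma$ already adjoined. If $\gamma=\alpha+1$, adjoin $z_\alpha=\pi_\alpha/\pi_\gamma$ by Proposition~\ref{prop-simple}(b). Otherwise, apply Proposition~\ref{prop-germ} to $z_\alpha$ and $z_\gamma$ in place of $b$ and $u$, adjoining the germ $(L_{\alpha,\gamma},z_\alpha)$ unless $\gamma=\omega^\nu$. The elements required to match are $\pi_\alpha/\pi_\gamma$ and, in the second case, the $\pi_{\alpha+n}/\pi_{\alpha+n+1}$. They do match, since the earlier steps involve only values $v\pi_\xi$ with $\xi\geq\gamma$.

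The result $F_B$ is a differential common base. It is generated over $F$ by the germs used and by the $z_\alpha$ and $\log\pi_\alpha$ for $\alpha\in B$, with their derivatives. If $B\subseteq B'$, then the germs used for $B$ are compositions of those used for $B'$ and of germs of $\log$ given by terms over $F_{B'}$. So $F_B\subseteq F_{B'}$, and the embeddings agree because they agree on generators. Take the union.
\end{proof}

\noindent
Let $F$ be a differential common base. A germ with center in $F$ is \textbf{available} if a single term over $F$ defines it in both models. Such germs may be added to $J$ without effect. Available germs are closed under composition and under translation of centers by elements of $\smallo_F$. We say that $a\in F^>$ \textbf{has a logarithm} if $\log a$ lies in $F$ and is the same in both models. This holds for $a\in1+\smallo_F$. For $a>C$, it holds if and only if $(\log,a)$ is available. Call $a\in F^{>C}$ \textbf{regular} if all germs $(L_{\alpha,\beta},L_\alpha a)$ are available.

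\begin{lemma}\label{lem-regular}
Let $a\in F^{>C}$ and $1\leq\theta<\omega^\nu$.
\begin{enumerate}
\item If $a$ is regular, then so is each element of $a+\smallo_F$.
\item $a$ is regular if and only if the germs of the ladder from $a$ to $L_\theta a$ are available and $L_\theta a$ is regular.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) follows by translation. For (2), induction on the Cantor normal form reduces us to $\theta=\omega^\mu$. Put $b\coloneqq L_\theta a$ and $\lambda\coloneqq\omega^{\mu+1}$. For $\alpha<\beta<\lambda$, the germ $(L_{\alpha,\beta},L_\alpha b)$ equals $(L_{\theta+\alpha,\theta+\beta},L_{\theta+\alpha}a)$. Suppose $\lambda<\omega^\nu$. The corresponding germs with $\beta=\lambda$ differ by the constant $1$. Moreover, $L_{\lambda+1}b-L_{\lambda+1}a=\log(1-1/L_\lambda a)$ is infinitesimal, so from index $\lambda+1$ on, the germs for $a$ and for $b$ are translates of each other. All the remaining germs are compositions of these.
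\end{proof}

\noindent
We call $F$ \textbf{good} if $C_F$ is a common $\Te$-submodel of $C$ and $C^*$, each element of $F^>$ has a logarithm, and each element of $F^{>C}$ is regular. Unions of chains of good bases are good. A model of $T_\nu$ which is a substructure of both $M$ and $M^*$ is good, with $J$ the set of all its germs, since legality of terms is absolute by Lemma~\ref{lem-gauss}(4).

\begin{lemma}\label{lem-good}
Let $F$ be a differential common base such that $C_F$ is a common $\Te$-submodel of $C$ and $C^*$. Suppose that each $a\in F^>$ satisfies $a\asymp m$ for some $m\in F^>$ which has a logarithm, and that if $a\succ1$, then $\log m\asymp w$ for some regular $w$. Then $F$ is good.
\end{lemma}
\begin{proof}
Write $a=cm(1+\epsilon)$ with $c\in C_F$ and $\epsilon\prec1$. This shows that $a$ has a logarithm. If $a\succ1$, then $\log_3a-\log_2w\prec1$, so $a$ is regular by Lemma~\ref{lem-regular}.
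\end{proof}

\begin{corollary}\label{cor-adjoin}
Let $E$ be good and let $u\in E^{>C}$.
\begin{enumerate}
\item $E\langle\exp u\rangle$ is good, via $\exp u\mapsto\exp u$. For each positive infinite $w$ in it, we have $v(\log w)\in\Gamma_E$.
\item Let $\theta$ be a limit ordinal, and consider ladders of length $\theta$ from $z$ and $z^*$ to $u$. If $z_\alpha$ and $z_\alpha^*$ match over $E$ for each single $\alpha<\theta$, then Proposition~\ref{prop-ladder} applies and yields a good base.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), put $z\coloneqq\exp u$. If $z\asymp a\in E^>$, then $u-\log a\in\cO_E$, so $z\in E$. Otherwise $z$ and $z^*$ match over $E$, since $az^q\succ1$ if and only if $\log a+qu>C$. Apply Proposition~\ref{prop-ladder} with $\theta=1$, and then Lemma~\ref{lem-good}.

For (2), let $m=a\prod_\alpha\pi_\alpha^{q_\alpha}$ be a finite product with $a\in E^>$ and rational exponents, and let $\alpha$ be least with $q_\alpha\neq0$. Since $vz_{\alpha+1}\notin\Gamma_E$, we see from~\eqref{eq-logpi} that $\log m$ is asymptotic to the dominant one of $\log a$ and $q_\alpha z_{\alpha+1}$. So $\log m$ is infinite and has the same sign as $\log m^*$. This is the matching condition. In the resulting base, all $z_\alpha$ are regular by Lemma~\ref{lem-regular}, so Lemma~\ref{lem-good} applies.
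\end{proof}

\section{Constructing immediate extensions}\label{sec-immediate}
\noindent
In this section, $E$ is good and $\omega$-free, and $y\in M$ is such that $\Sigma\coloneqq v(y-E)$ has no largest element. Then $\Sigma$ is a downward closed subset of $\Gamma_E$. A \textbf{pseudolimit} is an element of an extension of $E$ lying in every ball of $E$ which contains $y$. By saturation, there is a pseudolimit $y^*\in M^*$; fix any one. We call $\Sigma$ \textbf{special} if $(\Sigma-\gamma)^{\geq0}$ is closed under addition for some $\gamma\in\Sigma$; compare~\cite[Section 3.4]{ADH17}.

\begin{proposition}\label{prop-immediate}
$E$ has a proper good immediate extension. If $\Sigma$ is not special and no immediate differentially algebraic $H$-field extension of $E$ contains a pseudolimit, then $E\langle y,y',\ldots\rangle$ is such an extension, via $y\mapsto y^*$.
\end{proposition}

\noindent
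A \textbf{chart} is a triple $(a,b,x)\in E\times E^>\times E^{>C}$ with $y-a\prec b$. Its \textbf{coordinates} are the affine functions $Z_j(Y_0,\ldots,Y_j)$ over $E$ given by the formal identity
\[
Z_j(w,w',\ldots,w^{(j)})\ =\ \delta^j\big((w-a)/b\big),\qquad\delta\coloneqq\der/x'.
\]
A finite tuple lies \textbf{in} the chart if all its coordinates are infinitesimal. If $w$ is a pseudolimit in $M$ or $M^*$, then $(w,\ldots,w^{(j)})$ lies in every chart. We distinguish charts by numerical indices. Chart 2 is \textbf{finer} than chart 1 if $b_2\preceq b_1$ and $x_2\preceq x_1$. In that case, put $\rho\coloneqq b_2/b_1$ and $\vartheta\coloneqq x_2'/x_1'$. Then $x_1^{-2}\prec\vartheta\preceq1$, and the Leibniz rule gives
\begin{equation}\label{eq-charts}
Z^1\ =\ c+AZ^2.
\end{equation}
Here $c$ has infinitesimal entries, and $A$ is lower triangular with diagonal entries $\rho\vartheta^j$. All entries of $A$ are $\preceq\rho^{1/2}$: they are $\cO$-linear combinations of the $\delta_1^k\rho$, and $\delta_1^k(s^{2k})\preceq s^k$ for $s\preceq1$. In particular, a tuple in chart 2 lies in chart 1.

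\medskip\noindent
We define by recursion when $r$ is \textbf{free}, and in that case we put $F_r\coloneqq E\langle y,\ldots,y^{(r-1)}\rangle$. The number $0$ is free. The number $r+1$ is free if $r$ is free and there is no $h\in F_r$ such that $(y,\ldots,y^{(r-1)},h)$ lies in every chart.

\begin{lemma}\label{lem-free}
Suppose $r$ is free. Then $F_r$ exists and is an immediate extension of $E$. For each pseudolimit $w$ in $M$ or $M^*$, there is an embedding of $F_r$ over $E$ with $y^{(j)}\mapsto w^{(j)}$ for $j<r$. If $g(X)$ is a nonzero analytic function over $F_r$, then for each sufficiently fine chart, $g$ is obtained by substituting the coordinates of $(y,\ldots,y^{(r-1)})$ into an analytic function $\tilde g(Z_0,\ldots,Z_{r-1},X)$ over $E$ with $\|\tilde g\|\asymp\|g\|$.
\end{lemma}
\begin{proof}
Suppose this holds for $r$, and that $r+1$ is free. For each chart, the elements $h$ for which $(y,\ldots,y^{(r-1)},h)$ lies in the chart form a ball of $F_r$ containing $y^{(r)}$. These balls have no common point in $F_r$. So $v(y^{(r)}-F_r)$ has no largest element, and each ball of $F_r$ containing $y^{(r)}$ contains one of them. Their images contain $w^{(r)}$. Now apply Proposition~\ref{prop-simple}(a), the induction hypothesis, and~\eqref{eq-charts}.
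\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-immediate}]
A differential common base which is immediate over $E$ is good by Lemma~\ref{lem-good}. If every $r$ is free, then $\bigcup_rF_r$ is as required, by Lemma~\ref{lem-free} and Corollary~\ref{cor-diff}.

Otherwise, let $r\geq1$ be the largest free number, and take $h\in F_r$ such that $\bar y\coloneqq(y,\ldots,y^{(r-1)},h)$ lies in every chart. Fix a chart 0, and apply Lemma~\ref{lem-free} to the infinitesimal element $Z_r^0(\bar y)\in F_r$. Using~\eqref{eq-charts}, we find for each sufficiently fine chart 1 an analytic function $H$ over $E$ with
\begin{equation}\label{eq-implicit}
Z_r^1(\bar y)\ =\ H\big(Z_0^1(\bar y),\ldots,Z_{r-1}^1(\bar y)\big),
\end{equation}
whose values are $\preceq(b_0/b_1)x_0^{2r}$.

\emph{Suppose $\Sigma$ is special.} Choose chart 0 so that $(\Sigma-vb_0)^{\geq0}$ is the nonnegative part of a nontrivial convex subgroup $\Delta$ of $\Gamma_E$, and so that $vx_0\in\Delta$. Put $\fw\coloneqq(b_0/b_1)x_0^{2r}$, so $v\fw\in\Delta$ and $\fw\succeq x_1$. Let $z\coloneqq(y-a_1)/b_1$ and $\delta\coloneqq\der/x_1'$, and put
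\[
\widetilde H(X)\ \coloneqq\ H(z+X_0,\ldots,\delta^{r-1}z+X_{r-1})-\delta^rz.
\]
The tuples $\bar y$ and $(y,\ldots,y^{(r)})$ lie in every chart and differ only in their last entry. So~\eqref{eq-charts} and~\eqref{eq-implicit} give $v\widetilde H(0)>\Delta$. By (H5), there is $w$ with $vw>\Delta$ such that $z+w$ solves the equation $\delta^rZ=H(Z,\ldots,\delta^{r-1}Z)$. Then $y_1\coloneqq y+b_1w$ is a pseudolimit. The same argument, applied to $y^*$ and the image of $\bar y$, gives a pseudolimit $y_1^*\in M^*$ satisfying the same equation as $y_1$. By Lemma~\ref{lem-free}, $E\langle y_1,\ldots,y_1^{(r-1)}\rangle$ is an immediate extension of $E$ and a common base via $y_1^{(j)}\mapsto(y_1^*)^{(j)}$. The equation shows that it is differential.

\emph{Suppose $\Sigma$ is not special.} Take a positive $\rho\prec1$ in $E$ with $v(b_1\rho)\in\Sigma$ and $v(b_1\rho^2)\notin\Sigma$. Refine chart 1, keeping $b_1$, so that $x_1\preceq1/\rho$, and take a chart 2 of the form $(a_2,b_1\rho,x_1)$. Let $G$ be a multiple of $Z_r-H(Z_0,\ldots,Z_{r-1})$ by an element of $E$, with $\|G\|\asymp1$. Let $d$ be the degree of a monomial of $\Tay_0G$ with coefficient $\asymp1$. Put $n\coloneqq2(r+1)^2$, fix $N>2nd$, and let $P\in E[Y_0,\ldots,Y_r]$ be the Taylor polynomial of $G$ of degree $N$ at the origin of chart 2.

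Let chart 3 be finer than chart 2, and let $\|\cdot\|_3$ refer to its coordinates. The matrix $A$ relating charts 1 and 3, in dimension $r+1$, has $\det A\succeq\rho^n$. So the entries of $A^{-1}$ are $\preceq\rho^{-n}$. In the coordinates of chart 1, the expansion of $G$ at the origin of chart 3 still has a coefficient $\asymp1$ in degree $d$. Therefore, by Lemma~\ref{lem-gauss},
\[
\|G-P\|_3\ \preceq\ \rho^{N/2}\ \prec\ \rho^{nd}\ \preceq\ \|G\|_3.
\]
Since $G$ vanishes at $\bar y$, its constant term in chart 3 is $\prec\|G\|_3$. So $P\neq0$, and the constant term of $P$ in chart 3 is $\prec\|P\|_3$. The same then holds in every chart: if the constant term had least valuation in some chart, it would have least valuation in all finer ones. The expression of $P$ in a chart $(a,b,x)$ is the compositional conjugate by $x'$ of the differential polynomial $P(a+bY)$. Hence $P\in Z(E,y)$.

By Fact~\ref{fact-adh}(3), some immediate differentially algebraic $H$-field extension of $E$ is generated by a pseudolimit satisfying an equation of order at most $r$. In particular, this case cannot occur under the hypotheses of the second assertion. By Fact~\ref{fact-adh}(4), this extension embeds over $E$ into both $M$ and $M^*$. Let $y_1$ and $y_1^*$ be the images of its generator. By Lemma~\ref{lem-free}, the elements $y_1,\ldots,y_1^{(r-1)}$ are algebraically independent over $E$, and they generate an immediate common base via $y_1^{(j)}\mapsto(y_1^*)^{(j)}$. The element $y_1^{(r)}$ is algebraic over $E(y_1,\ldots,y_1^{(r-1)})$. So it lies in this base, and it is sent to $(y_1^*)^{(r)}$, because an ordered field embedding has at most one order-preserving extension to an algebraic extension. Thus the base is differential.
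\end{proof}

\section{Model completeness}\label{sec-main}
\noindent
Call a good base $E$ \textbf{coinitial} if $E^{>C}$ is coinitial in $M^{>C}$. Then $E$ and all its good extensions are $\omega$-free by Fact~\ref{fact-adh}(1). We first show how to reach this situation.

\begin{proposition}\label{prop-coinitial}
Each good $\omega$-free base $E$ has a coinitial good extension with the same constant field. If $E$ is closed under $\exp$, then $E$ is cofinal in this extension.
\end{proposition}
\begin{proof}
Suppose $y\in M$ and $C<y<E^{>C}$. Take $y^*\in M^*$ with $C^*<y^*<E^{>C}$. Fix $\beta$, and put $y_\beta\coloneqq L_\beta y$ and $g_\beta\coloneqq\log y_\beta'$. Lemma~\ref{lem-logratio} gives
\[
\log x'-g_\beta\ \sim\ \log x\qquad(x\in E^{>C}),
\]
and likewise for $g_\beta^*$.

We claim that no element $g$ of an immediate differentially algebraic $H$-field extension $E'$ of $E$ satisfies $\log x'-g\preceq\log x$ for all $x\in E^{>C}$. Indeed, $E'$ is $\omega$-free, so there is $w\succ1$ in $E'$ with $g'-w^{\dagger\dagger}\succeq w^\dagger$. Take $w_0\in E^>$ with $w_0\asymp w$ and put $x\coloneqq\log w_0$. Then $x'\sim w^\dagger$, so $w^{\dagger\dagger}-(x')^\dagger\prec x^\dagger$. If $\log x'-g\preceq\log x$, then $(x')^\dagger-g'\preceq x^\dagger$. Since $x^\dagger\prec w^\dagger$, this is a contradiction.

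It follows that $v(g_\beta-E)=\Gamma_E^{<0}$, which is not special. By Proposition~\ref{prop-immediate} and Corollary~\ref{cor-adjoin}(1), the element $g_\beta$, its derivatives, and $y_\beta'=\exp g_\beta$ generate a good extension $K_\beta$ of $E$, with generators sent to their starred versions. Each positive infinite $w\in K_\beta$ has $v(\log w)\in\Gamma_E$, so $y$ and $y^*$ lie below $K_\beta^{>C}$. Hence $K_\beta\langle y_\beta\rangle$ is a differential common base by Proposition~\ref{prop-simple}(b).

For $\beta\geq1$, consider the ladder from $y$ to $y_\beta$. The logarithm of a nontrivial product of rational powers of $y_\beta$ and the $\pi_\alpha$ is asymptotic to $qy_{\alpha+1}$, for some $q\in\Q^\times$ and $\alpha\leq\beta$ determined by the exponents. For $a\in K_\beta^>$, either $\log a\preceq1$ or $\log a\succ y$. So Proposition~\ref{prop-ladder} applies. It gives a differential common base $F_\beta$, generated over $E$ by the germs of the ladder and the $y_\alpha$ and $g_\alpha$ for $\alpha\leq\beta$, with their derivatives. The $F_\beta$ form a chain. In their union, $y$ is regular, so the union is good by Lemma~\ref{lem-good}. Each $F_\beta$ is grounded, since $vy_\beta$ lies in the smallest nontrivial archimedean class of its value group. So the union is $\omega$-free.

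Now iterate, taking unions at limit stages. At each step, the logarithm of each new positive element is bounded by an element of the previous field. This gives the last assertion.
\end{proof}

\noindent
Suppose that $E$ is coinitial, and that $w\in M\setminus E$ and $w^*\in M^*$ realize the same cut in $E$. Then $w$ and $w^*$ satisfy the same relations $\prec$, $\succ$, and $\sim$ with elements of $E$. For example, if $w\succ a\neq0$, then $|w|>x|a|$ for some $x\in E^{>C}$.

\begin{proposition}\label{prop-nested}
Let $E\neq M$ be a coinitial good base with $C_E=C$. Suppose that $E^{>C}$ is closed under all hyperexponentials $E_\alpha$, and that $v(w-E)$ has a largest element for each $w\in M$. Then $E$ has a proper good extension.
\end{proposition}
\begin{proof}
Each element of $M\setminus E$ can be written as $b\pm z^{\pm1}$, with $b\in E$, $z>C$, and $vz\notin\Gamma_E$. Start with any $z_0>C$ with $vz_0\notin\Gamma_E$. Given $z_n$, let $\theta_n$ be the least $\alpha$ with $v(L_\alpha z_n)\in\Gamma_E$, if there is one. Then $u_n\coloneqq L_{\theta_n}z_n\notin E$, and we write
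\[
u_n\ =\ b_n\pm z_{n+1}^{\pm1},\qquad u_n\sim b_n\in E,\quad z_{n+1}>C,\quad vz_{n+1}\notin\Gamma_E.
\]
If there is no such $\alpha$, we put $\theta_n\coloneqq\omega^\nu$, choose $u_n\in E^{>C}$ below all $L_\alpha z_n$, and stop. Such a $u_n$ exists because $M$ is $\aleph_0$-saturated and $E$ is coinitial. In either case, we have a ladder of length $\theta_n$ from $z_n$ to $u_n$.

If $\theta_n=\alpha+1$, then the exponent of $z_{n+1}$ is $+1$, since otherwise $L_\alpha z_n\sim\exp b_n\in E$. We claim that $z_{n+1}\prec L_\alpha z_n$ for all $\alpha<\theta_n$. This is clear if the exponent is $+1$. Otherwise $\theta_n$ is a limit, and the germ $(G,a)\coloneqq(L_{\alpha+1,\theta_n},L_{\alpha+1}z_n)$ is slow. If the claim fails for $\alpha$, then
\[
b_n-G(a)\ \preceq\ 1/L_\alpha z_n\ \prec\ a^{-2}\ \prec\ G^{[1]}(a).
\]
By (H4), the normalization of $(G,a)$ maps $\smallo$ onto $\smallo$. So $G^{-1}(b_n)\in E\cap(a+\smallo)$, contradicting $va\notin\Gamma_E$.

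Let $\cW$ be the list of all $L_\alpha z_n$ with $\alpha<\theta_n$, ordered lexicographically by $(n,\alpha)$. It is strictly $\prec$-decreasing, and no member has its value in $\Gamma_E$. Each $w=L_\alpha z_n$ has a successor $w^+$ in $\cW$. Put $\pi_w\coloneqq w'/u_n'$. By~\eqref{eq-logpi} and the formula for $u_n$, there is $c_w\in E$ with
\begin{equation}\label{eq-nested}
\log\pi_w-c_w\ \sim\ \pm w^+.
\end{equation}
Let $z_0^*\in M^*$ realize the cut of $z_0$ in $E$, and define the starred objects by the same formulas. Since $E^{>C}$ is closed under all $L_\alpha$ and $E_\alpha$, each $w^*$ realizes the cut of $w$. So~\eqref{eq-nested} holds in $M^*$ with the same $c_w$ and the same sign. Let $m$ be the product of an element of $E^>$ and a nontrivial product of rational powers of the $\pi_w$. By~\eqref{eq-nested}, $\log m$ is infinite, and it is asymptotic either to an element of $E$ or to a rational multiple of a member of $\cW$. The same description holds for $\log m^*$. Thus $(\pi_w)_{w\in\cW}$ and $(\pi_w^*)_{w\in\cW}$ match over $E$.

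If the construction stops at $N$, apply Proposition~\ref{prop-ladder} to the ladders of $z_N,z_{N-1},\ldots,z_0$, in this order, and call the result $F$.

Suppose it does not stop, and fix $N$. Put $w_0\coloneqq z_N$ and $w_{j+1}\coloneqq w_j^+$. Starting from $y_0\coloneqq z_N$, we construct $y_j\in M$ and $c_j\in E$ with
\[
\log|y_j|-c_j\ \sim\ \pm w_{j+1},\qquad y_{j+1}\ =\ y_j^\dagger-c_j'.
\]
For $j=0$, a suitable $c_0$ exists because $\log z_N$ is $w_1$ or $u_N$. Given $c_j$, we have $y_{j+1}\sim\pm w_{j+1}'\sim\pm b_n'\pi_{w_{j+1}}$ for the appropriate $n$, so~\eqref{eq-nested} provides $c_{j+1}$. The same relations hold in $M^*$. Also, $y_0$ is $\pi_{w_0}$ or $\pi_{w_0}/\pi_{w_1}$. So $(|y_j|)$ and $(|y_j^*|)$ match over $E$, and $E\langle y_0,y_1,\ldots\rangle$ is a differential common base. Its value group involves only the $v\pi_w$ with $w\preceq z_N$. We may therefore apply Proposition~\ref{prop-ladder} to the ladders of $z_{N-1},\ldots,z_0$. The resulting base is generated over $E$ by the generators of these ladders and by $z_N$ and its derivatives. As $N$ grows, these common bases form a chain. Let $F$ be their union.

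In both cases, the germs of each ladder are available in $F$. Each $u_n$ is regular by Lemma~\ref{lem-regular}, since it is asymptotic to an element of $E$. So all members of $\cW$ are regular, and $F$ is good by Lemma~\ref{lem-good}.
\end{proof}

\begin{proposition}\label{prop-embed}
Let $E$ be good and $\omega$-free, and let $j\colon C\to C^*$ be an embedding of $\Te$-models over $C_E$. Then there is an $\cL_\nu$-embedding $M\to M^*$ over $E$ which extends $j$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop-coinitial}, we may assume that $E$ is coinitial. Adjoin the constants along $j$, using Proposition~\ref{prop-simple}(c). The result is good by Corollary~\ref{cor-diff} and Lemma~\ref{lem-good}. By Zorn's lemma, we may now assume that $C_E=C$ and that $E$ has no proper good extension. We need to show that $E=M$. By Proposition~\ref{prop-immediate}, each set $v(w-E)$ has a largest element. So by Proposition~\ref{prop-nested}, it suffices to show that $E^{>C}$ is closed under all hyperexponentials.

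If it is not, let $\theta$ be least such that $u\coloneqq L_\theta z\in E$ for some $z\in M^{>C}\setminus E$. By Corollary~\ref{cor-adjoin}(1), $\theta$ is a limit. Let $\alpha<\theta$, so $z_\alpha\notin E$. Suppose $vz_\alpha\in\Gamma_E$. Then $z_{\alpha+1}\in c+\smallo$ for some $c\in E$. By minimality of $\theta$, we have $c\in L_{\alpha+1}(E^{>C})$, so the germ $(L_{\alpha+1,\theta},c)$ is available. Then $z_{\alpha+1}-c$ is a nonsingular zero of $L_{\alpha+1,\theta}(c+X)-u$, so $z_{\alpha+1}\in E$, a contradiction. Thus $vz_\alpha\notin\Gamma_E$.

Let $z^*\coloneqq E_\theta(u)$, computed in $M^*$. For $a\in E^{>C}$, we have $a<z_\alpha$ if and only if $L_\theta(E_\alpha a)<u$, and here $E_\alpha a\in E$. So $z_\alpha$ and $z_\alpha^*$ realize the same cut, and they match over $E$. Corollary~\ref{cor-adjoin}(2) now gives a proper good extension of $E$, a contradiction.
\end{proof}

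\begin{theorem}\label{thm-main}
The theory $T_\nu$ is model complete. Its extension by the axiom $\der\smallo\subseteq\smallo$ is complete.
\end{theorem}
\begin{proof}
Let $E\subseteq M$ be models of $T_\nu$. We may assume that $M$ is $\aleph_0$-saturated. Let $M^*$ be an $|M|^+$-saturated elementary extension of $E$. Then $E$ is good and $\omega$-free, and $C$ embeds into $C^*$ over $C_E$ because $\Te$ is model complete. By Proposition~\ref{prop-embed}, $M$ embeds into $M^*$ over $E$. Robinson's test gives model completeness.

Now let $M$ and $M^*$ have small derivation. Since $\Te$ is complete, we can identify $C$ with a $\Te$-submodel of $C^*$. Then $(C,\emptyset)$ is a common base. Take $x\in M$ and $x^*\in M^*$ with derivative $1$; both are positive infinite. For $\beta\geq1$, put $x_\beta\coloneqq L_\beta x$. The common base $C\langle x_\beta\rangle$ is differential for the derivations $\der/x_\beta'$ and $\der/(x_\beta^*)'$. Using these derivations, apply Proposition~\ref{prop-ladder} to the ladder from $x$ to $x_\beta$; the matching condition holds by~\eqref{eq-logpi}. The resulting base contains $\pi_0=1/x_\beta'$, which is sent to $1/(x_\beta^*)'$. So it is differential for $\der$ as well. As in the proof of Proposition~\ref{prop-coinitial}, the union of these bases is good and $\omega$-free. Hence $M$ embeds into $M^*$, and the embedding is elementary.
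\end{proof}

\begin{corollary}\label{cor-dec}
If $\cR$ is the real field and $\nu\leq\omega$, then $\Th(\Hy_\nu)$ is decidable relative to $\Th(\R_{\exp})$. It is decidable if Schanuel's conjecture holds.
\end{corollary}
\begin{proof}
The complete axiomatization in Theorem~\ref{thm-main} is computably enumerable relative to $\Th(\R_{\exp})$. The latter theory is decidable under Schanuel's conjecture~\cite{MW96}.
\end{proof}

\begin{corollary}\label{cor-tame}
Let $K\models T_\nu$.
\begin{enumerate}[(i)]
\item Each definable subset of $C_K^n$ is definable in the $\Te$-model $C_K$.
\item Each definable subset of $K$ contains or is disjoint from an interval $(a,+\infty)$.
\item For each definable $g\colon K\to K$, there is $\alpha<\omega^\nu$ with $|g(y)|\leq E_\alpha(y)$ for all sufficiently large $y$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take elementary extensions $K\preceq M\preceq M^*$, saturated as above. If $c,c^*\in C^n$ have the same $\Te$-type over $C_K$, then we can choose $j$ in Proposition~\ref{prop-embed} with $j(c)=c^*$. By model completeness, $c$ and $c^*$ have the same $\cL_\nu$-type over $K$. Compactness gives (i).

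Let $K_1$ be a coinitial good extension of $K$ in which $K$ is cofinal. Let $y\in M$ and $y^*\in M^*$ be greater than $K$. Then all $L_\alpha y$ and $L_\alpha y^*$ are greater than $K_1$. So Corollary~\ref{cor-adjoin}(2), with $\theta=\omega^\nu$ and any $u\in K^{>C}$, gives a good base $K_2$ in which $y\mapsto y^*$. By Proposition~\ref{prop-embed}, $y$ and $y^*$ have the same type over $K$. This gives (ii).

For (iii), take $y^*=y$. The powers of $y$ are cofinal in $K_2$. Suppose that $w\coloneqq|g(y)|$ exceeds $E_\alpha y$ for every $\alpha$. Then all $L_\alpha w$ and $L_\alpha(w+1)$ are greater than $K_2$, in both models. A second application of Corollary~\ref{cor-adjoin}(2) shows that $(y,w)$ and $(y,w+1)$ have the same type over $K$, which is absurd. So $|g(y)|\leq E_\alpha y$ for some $\alpha$, and (iii) follows from (ii).
\end{proof}

\subsection{Other models}
Proposition~\ref{prop-model} uses nothing about $\Hy$ beyond Fact~\ref{fact-H}. So it applies to the surreal numbers, with the hyperlogarithms of~\cite{BH23}, for any derivation with the properties listed there. Any $\cL_\nu$-embedding between two such fields is elementary.

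\medskip\noindent
As is usual for hyperseries, our hyperlogarithms are defined only at positive infinite arguments. We have not treated expansions in which they also act on the constants, as the Abel function of~\cite{CKP26} does. Nor have we shown that a Hardy field can be a model of $T_\nu$ for $\nu\geq2$. By Theorem~\ref{thm-main}, verifying (H1)--(H5) in a Hardy field would transfer every first-order statement about hyperseries to germs of real functions.

\end{document}
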